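\documentclass{article}
\usepackage{amsmath,amssymb}
\def\proc#1{\medbreak\noindent{\bf #1}\ \ignorespaces}
\def\ep{\noindent{\hfill$\diamondsuit$}\medbreak}
\def\TT{{\mathbb T}}
\def\RR{{\mathbb R}}
\def\eps{\varepsilon}
\def\id{{\rm id}}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{corollary}[prop]{Corollary}
\begin{document}

\title{Islands on Every Smooth Strictly Convex Billiard\\ but the Circle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the billiard in any $C^{20}$ oval which is not real analytic has infinitely many stable elliptic periodic orbits. We also show that the billiard in a $C^\infty$ oval either has islands accumulating on the boundary or is integrable near the boundary. Together with the recently announced solution of the near-boundary Birkhoff conjecture, this implies that every $C^{20}$ oval other than an ellipse has infinitely many islands, and that the circle is the only one with none.

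The proofs use weighted Fourier estimates at the resonances $1/q$, Moser's Twist Theorem, and a KAM iteration which can only be stopped by an island.
\end{abstract}

\section{Introduction}

Let $\alpha$ be an oval, that is, a simple closed plane curve with positive curvature. It is $C^k$, or analytic, if it has a regular parametrization of that class. An impact of a billiard particle on $\alpha$ is described by the arclength $s$ and the angle $\vartheta\in(0,\pi)$ between the outgoing velocity and the tangent. Passing from one impact to the next defines the billiard map $T$, a $C^{k-1}$ diffeomorphism of an annulus which preserves the area $\sin\vartheta\,ds\,d\vartheta$. We call $\vartheta=0$ the boundary.

A periodic point is elliptic if its eigenvalues are not real, and parabolic if they are $\pm1$. An {\em island} is a closed disk with $C^1$ boundary, invariant under some $T^n$, such that $T^n$ is conjugate to an irrational rotation on the boundary of the disk and there is an elliptic or parabolic periodic point inside. It is an {\em elliptic island} if this point can be taken elliptic. An elliptic orbit is {\em Moser stable} if its eigenvalues are not roots of unity of order at most 4 and its first Birkhoff coefficient $\tau_1$ is not zero. If $k\ge5$, such an orbit is surrounded by arbitrarily small elliptic islands \cite{mos2,her}. We say that islands {\em accumulate on the boundary} if every strip $0<\vartheta<\eta$ contains one.

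Dias Carneiro, Oliffson Kamphorst and Pinto de Carvalho \cite{dop} proved that a $C^5$ oval with an elliptic 2-periodic orbit can be $C^2$-approximated by ovals with an elliptic island. The coefficient $\tau_1$ was then computed for period two in \cite{op}, and the stabilization of elliptic orbits of higher period was treated by Bunimovich and Grigo \cite{bg}. These results start from an orbit known to be elliptic, and there are ovals whose 2-periodic orbits are all hyperbolic \cite{koz}. The genericity theorems of \cite{dop2,xz,bfls} give nondegeneracy of periodic orbits and homoclinic points, but do not produce elliptic orbits. It was asked in \cite{dop} whether every sufficiently smooth oval has one.

Here we assume no elliptic orbit and we do not perturb the curve. We prove the following.
\begin{itemize}
\item Every $C^{20}$ oval which is not analytic has infinitely many Moser stable orbits (Theorem \ref{th:nonan}). Hence, for $5\le k\le\infty$, elliptic islands exist on an open and dense subset of {\em all} $C^k$ ovals, in the $C^k$ topology (Corollary \ref{cor:gen}).
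\item For a $C^\infty$ oval, either islands accumulate on the boundary or a neighbourhood of the boundary is foliated by invariant curves (Theorem \ref{th:alt}).
\item Islands accumulate on the boundary for every $C^{20}$ oval except the ellipses, and only the circle has no island at all (Theorem \ref{th:main}).
\end{itemize}
The last statement follows from the first two and the solution of the near-boundary Birkhoff conjecture in the preprints \cite{oa1,oa2}. No other proof in this paper uses those preprints. For analytic ovals we do not exclude that the periodic points in our islands are parabolic.

That the $q$-th Fourier coefficient of the boundary obstructs a caustic with rotation number $1/q$ is an idea found in \cite{rr,adk,kz}. In \cite{oa1,oa2} the vanishing of these obstructions is used to prove that an integrable $C^\infty$ oval is analytic, with essentially the same unknown function as in our section 2. We show instead that, for a non-analytic oval, infinitely many of the resonant potentials are close to a multiple of a cosine. Those papers also divide at resonances in a Newton scheme, assuming that the resonant curves exist. Invariant curves inside resonances were studied in \cite{mnt,bc} under nondegeneracy assumptions on the potential, which we have to do without.

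The paper is arranged as follows. In section 2 we expand the generating function near the boundary. Sections 3 and 4 treat non-analytic ovals. In section 5 we find an island in an arbitrary potential well, and in section 6 we use it to prove an alternative for nearly integrable twist maps. Section 7 returns to billiards, and section 8 lists what remains open. We write $\TT=\RR/{\mathbb Z}$ and $|\cdot|_j$ for the $C^j$ norm.

\section{The Generating Function near the Boundary}

Let $\alpha$ be a $C^{20}$ oval with radius of curvature $R$ and tangent angle $\varphi$. After a homothety, $\int R^{-2/3}ds=1$. Let $x\in\TT$ be Lazutkin's parameter \cite{laz}, $dx=R^{-2/3}ds$, and put $a=-\frac13\log R$. This is a $C^{18}$ function of $x$, and
$$d\varphi=e^{a}dx,\qquad ds=e^{-2a}dx .$$
In particular, if $a$ is analytic then so is $\alpha$.

For $x'=x+\Delta$ with $\Delta>0$ small, let $L(x,x')$ be 24 times the difference between the arc and the chord joining the corresponding points. In area preserving coordinates, $T$ is the map $(x,-L_1)\mapsto(x',L_2)$, where subscripts denote partial derivatives.

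\begin{lemma}\label{lem:L}
We have $L=\Delta^3+\Delta^5G$ with $G=G^0+Q$, where
$$G^0=-3\int_0^1t^2(1-t)^2a''(x+t\Delta)\,dt,\qquad
Q=\Delta^{-2}\,\Psi_2\big(\Delta b,\Delta e^{a(x)}\big),$$
and $b(t)=\int_0^ta'(x+\tau\Delta)\,d\tau$. Here $\Psi_2(c,z)$ is a universal power series in $c\in C[0,1]$ and $z$, with no constant or linear term. It converges for small $(c,z)$, also when $c(t)$ and $z$ take values in a commutative unital Banach algebra.
\end{lemma}

\proc{Proof:} Put $c(t)=a(x+t\Delta)-a(x)=\Delta b(t)$, $z=\Delta e^{a(x)}$, $\Phi(t)=\int_0^te^{c}$, and
$$m=\int_0^1e^{-2c},\qquad
n=\int_0^1\!\!\int_0^1\frac{1-\cos z(\Phi(t)-\Phi(t'))}{z^2}\,e^{-2c(t)-2c(t')}\,dt\,dt' .$$
The arc has length $\Delta e^{-2a(x)}m$ and the chord has length $\Delta e^{-2a(x)}\sqrt{m^2-z^2n}$. So $L=\Delta^3\Psi(c,z)$, where
$$\Psi=\frac{24\,n}{m+\sqrt{m^2-z^2n}} .$$
This is built from integrals, products and convergent Taylor series, which gives the last assertion. It is even in $z$, and $\Psi(c,0)=12\int(\Phi-\bar\Phi)^2e^{-2c}$, where $\bar\Phi$ is the mean of $\Phi$ with weight $e^{-2c}$. Hence $\Psi(0,0)=1$, and the linear part of $\Psi$ is
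$$\int_0^1\big(36t(1-t)-6\big)c(t)\,dt=-3\int_0^1t^2(1-t)^2c''(t)\,dt=\Delta^2G^0 .$$
Let $\Psi_2$ be the rest of the series. \ep

These formulas define $G$ for any periodic function $a$, whether or not it comes from a closed curve. If $a$ and $\tilde a$ lie in a bounded subset of $C^{16}$ then, on a fixed strip around $\Delta=0$,
\begin{equation}\label{eq:lipG}
|G|_{14}\le C,\qquad |G-\tilde G|_4\le C|a-\tilde a|_6 .
\end{equation}

\section{Resonances of a Non-Analytic Oval}

In this section and the next, $\alpha$ is $C^{20}$ and not analytic. Constants may depend on $\alpha$ but not on $q$. Fix $\Lambda>\sup_{k\ge1}k^{18}|\hat a(k)|$.

\begin{lemma}\label{lem:sel}
There are infinitely many $q$ for which one can find $\sigma>0$ such that
$$|\hat a(k)|\le\Lambda k^{-18}e^{-\sigma\min(k,q)}\quad\hbox{for all }k\ge1,$$
with equality at $k=q$.
\end{lemma}

\proc{Proof:} Write $b_k=k^{18}|\hat a(k)|/\Lambda=e^{-k\sigma_k}$, with $0<\sigma_k\le\infty$. We have $b_k\to0$ by the Riemann--Lebesgue lemma, and $\liminf\sigma_k=0$ because $a$ is not analytic. So there are arbitrarily large $q_0$ with $\sigma_{q_0}=\min_{k\le q_0}\sigma_k<\infty$. Let $q$ maximize $b_k$ over $k\ge q_0$, and put $\sigma=\sigma_q$. Then $b_k\le b_q$ for $k\geq q$. For $q_0\le k\le q$, the inequality $b_k\le b_q$ gives $\sigma_k\ge\sigma$. For $k<q_0$ we have $\sigma_k\ge\sigma_{q_0}\ge\sigma$. \ep

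Fix such a $q$, large, and put $\eps=1/q$ and $K=q^{3/2}$. For functions of $\theta\in\TT$ define
$$\|f\|_j=\sup_k\,(1+|k|)^je^{\sigma\min(|k|,q)}|\hat f(k)| .$$
Since $\min(|k|,q)$ is subadditive, $\|fg\|_j\le C_j\|f\|_j\|g\|_j$ for $j\ge2$, with $C_j$ independent of $q$ and $\sigma$. Also $|f|_{j-2}\le C_j\|f\|_j$ and $\|a\|_{18}\le C$. Let $X$ be the Banach algebra with norm $\|\cdot\|=\|\cdot\|_{15}$.

Let $a^\flat$ be the part of $a$ with frequencies $|k|\le K$. We mark with $\flat$ the objects obtained from $a^\flat$ by the formulas of Lemma \ref{lem:L}.

\begin{lemma}\label{lem:comp}
Evaluate $G^\flat$, $G^\flat_1$ and $G^\flat_2$ at $(\theta+v_0(\theta),\theta+\eps+v_1(\theta))$, where $\|v_0\|,\|v_1\|\le1/(2K)$. This gives three uniformly bounded $X$-valued maps of $(v_0,v_1)$. The first has Lipschitz constant $O(1)$, and the other two have Lipschitz constant $O(K)$. Moreover $\|Q^\flat(\theta,\theta+\eps)\|_{17}\le C$.
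\end{lemma}

\proc{Proof:} Allow complex $v_0,v_1$ of norm less than $1/K$, and put $v_t=(1-t)v_0+tv_1$. For $i\le3$ we have $\|(a^\flat)^{(i+n)}\|\le C(2\pi K)^n$. So the Taylor series in $v_t$ of $(a^\flat)^{(i)}(\theta+t\eps+v_t)$ converges in $X$, with a uniform bound. The three functions involve only these derivatives, and $\Delta=\eps+v_1-v_0$ has norm $O(\eps)$. By Lemma \ref{lem:L} they are bounded analytic maps into $X$.

Cauchy's estimates give the Lipschitz constants $O(K)$ on the smaller ball. The partial derivatives of the first map are the multiplications by $G^\flat_1$ and $G^\flat_2$, so they are bounded. The last assertion holds because $Q^\flat$ involves only $a^\flat$ and its first derivative. \ep

Write $f^\pm(\theta)=f(\theta\pm\eps)$ and $\nabla f=(f^+-f)/\eps$. Let $\Pi$ be the projection on the frequencies divisible by $q$. On the kernel of $\Pi$ the operator $\nabla$ has an inverse of norm at most $1/4$, since $2q|\sin(\pi k/q)|\ge4$ when $q$ does not divide $k$. For a circle map $u$, put
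$$E(u)=L_1(u,u^+)+L_2(u^-,u).$$

\begin{prop}\label{prop:pot}
Let $\delta=36\pi^{-2}\eps^3|\hat a(q)|$. There is a diffeomorphism $u=\id+v$ of $\TT$, with $|v|_{13}+|\nabla v|_{13}=O(\eps^2)$, such that
$$E(u)=\delta q\,\big(V'(\xi)+O(q^{-1/2})\big)$$
in the $C^3$ norm with respect to $\xi=q\theta$. The function $V$ is 1-periodic and $|V|_{10}\le C$. For some $\xi_0$ and all $i\le4$, the $i$-th derivatives of $V$ and of $\cos2\pi(\xi-\xi_0)$ differ by at most $10^{-3}(2\pi)^i$.
\end{prop}

\proc{Proof:} We first work with $L^\flat$. Let $d=\nabla v$, so that $u^+-u=\eps(1+d)$. Evaluating $G^\flat$ and its derivatives at $(u,u^+)$, we get
$$E^\flat(u)^+=-\eps^3\,\nabla\big[6d+3d^2+\eps^2\Xi_1\big]+\eps^5\,\Xi_2,$$
where
$$\Xi_1=5(1+d)^4G^\flat-\eps(1+d)^5G^\flat_1,\qquad \Xi_2=(1+d)^5(G^\flat_1+G^\flat_2).$$
So, when $\Pi v=0$, the equation $(1-\Pi)E^\flat(u)=0$ is equivalent to
$$6d=-(1-\Pi)(3d^2+\eps^2\Xi_1)+\eps^2\nabla^{-1}(1-\Pi)\Xi_2,\qquad v=\nabla^{-1}d .$$
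Consider the real $d$ with $\Pi d=0$ and $\|d\|\le C_0\eps^2$. Lemma \ref{lem:comp} applies, since $\eps^2K\to0$. It shows that the right hand side has norm at most $C\eps^2$, with $C$ independent of $C_0$ for large $q$, and has Lipschitz constant $O(\eps^2K)$. The contraction principle gives a solution with $\|v\|+\|d\|=O(\eps^2)$.

Put $W=\Pi L^\flat(u,u^+)$. Since $E^\flat(u)$ is $\eps$-periodic and $\Pi u'=1$,
$$W'=\Pi\big(E^\flat(u)\,u'\big)=E^\flat(u).$$
As $\Pi d=0$, Lemma \ref{lem:comp} gives
$$W=\eps^3+\eps^5\,\Pi G^\flat(\theta,\theta+\eps)+O(\eps^7)\quad\hbox{in }X.$$
We use $\int_0^1t^2(1-t)^2e^{2\pi ijt}dt=-24(2\pi j)^{-4}$, the bound on $Q^\flat$, and the equality $|\hat a(q)|=\Lambda q^{-18}e^{-\sigma q}$. For $j\ge1$ they give
$$\hat W(jq)=-\frac{18}{\pi^2}\,\eps^3\Big(j^{-2}\,\widehat{a^\flat}(jq)+O(q^{-1}j^{-15})\,|\hat a(q)|\Big).$$
Define $V$ by $W(\theta)=\hat W(0)+\delta V(q\theta)$. Lemma \ref{lem:sel} gives $|\hat a(jq)|\le j^{-18}|\hat a(q)|$. So the first harmonic of $V$ has amplitude $1+O(1/q)$, and the $j$-th has amplitude at most $j^{-20}+O(q^{-1}j^{-15})$. This proves the assertions about $V$.

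Finally, by (\ref{eq:lipG}),
$$|E(u)-E^\flat(u)|_3\le C\eps^4|a-a^\flat|_6\le C\eps^4K^{-11}e^{-\sigma q}\le C\eps^{5/2}|\hat a(q)|,$$
which is $O(q^{-1/2})\,\delta q$. \ep

\section{Elliptic Islands}

\begin{theorem}\label{th:nonan}
Let $\alpha$ be a $C^{20}$ oval which is not analytic. For infinitely many $q$, its billiard map has a Moser stable $q$-periodic orbit with rotation number $1/q$. The corresponding elliptic islands accumulate on the boundary.
\end{theorem}

\proc{Proof:} Take $q$ and $u$ as in Proposition \ref{prop:pot} and put ${\cal L}(\theta,\theta')=L(u(\theta),u(\theta'))$. The function $m=-{\cal L}_{12}$ is bounded in $C^{10}$. By Lemma \ref{lem:L},
$$\mu(\theta):=m(\theta,\theta+\eps)=6\eps+O(\eps^3)\quad\hbox{in }C^{10}.$$
Write $\theta'=\theta+\eps+\zeta$, and use the area preserving coordinates $\theta$ and $y={\cal L}_1(\theta,\theta+\eps)-{\cal L}_1(\theta,\theta')$. With $Z=u'E(u)$, the map $T$ is given by
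$$y=\int_0^\zeta m(\theta,\theta+\eps+\tau)\,d\tau,\qquad
y'=Z(\theta')+\int_0^\zeta m(\theta+\tau,\theta')\,d\tau .$$
Hence
$$y=\mu\zeta+O(\zeta^2),\qquad y'-y=Z(\theta')+\tfrac12\mu'\zeta^2+O(\zeta^3),$$
where $O(\zeta^j)$ is $\zeta^j$ times a function bounded in $C^5$.

Let $\gamma=(\delta q^3/6)^{1/2}=O(q^{-9})$, and rescale by $\xi=q\theta$, $y=6\eps^2\gamma Y$. For $|Y|\le2$ the first equation gives $\zeta=\eps\gamma(Y+O(\eps^2))$. So, in the $C^3$ norm,
$$\xi'=\xi+1+\gamma\big(Y+O(q^{-1/2})\big),\qquad Y'=Y+\gamma\big(V'(\xi)+O(q^{-1/2})\big).$$
Let $F$ be $T^q$ followed by the deck translation $\xi\mapsto\xi-q$, and let $\eta=q\gamma=O(q^{-8})$. Since $V$ is 1-periodic, composing the $q$ steps gives
\begin{equation}\label{eq:F}
F=\id+\eta\big((Y,V'(\xi))+O(q^{-1/2})\big)\quad\hbox{in }C^3\hbox{ on }|Y|\le1 .
\end{equation}

Let $\xi_*$ be a maximum point of $V$. There $\cos2\pi(\xi_*-\xi_0)\ge0.998$, so $V''(\xi_*)<-1$ and $V^{(4)}(\xi_*)>1$. Thus $(\xi_*,0)$ is a center of the vector field $(Y,V'(\xi))$. The derivative of its frequency with respect to the action is given by the classical formula
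$$\frac{3V''V^{(4)}-5(V''')^2}{24\,(V'')^2}\,(\xi_*),$$
which is negative and bounded away from zero. By (\ref{eq:F}), $F$ has a fixed point at distance $O(q^{-1/2})$ from $(\xi_*,0)$. As $F$ preserves area, its eigenvalues are $\lambda^{\pm1}=e^{\pm i\nu}$ with $\nu=\eta(|V''(\xi_*)|^{1/2}+o(1))$. So the point is elliptic and has no resonance of order at most 4.

A uniformly bounded linear change diagonalizes the linear part, and the higher Taylor coefficients are then $O(\eta)$. The coefficient $\tau_1$ is linear in the cubic coefficients and quadratic in the quadratic ones, and its only denominators are $\lambda-1$ and $\lambda^3-1$ and their conjugates. Therefore $\tau_1/\eta$ is a continuous function of $\eta$ and of the 3-jet of $(F-\id)/\eta$, up to and including $\eta=0$. The time-$\eta$ map of the vector field also satisfies (\ref{eq:F}), so the two values of $\tau_1/\eta$ differ by $o(1)$. Hence $\tau_1\ne0$ for large $q$. The orbit has rotation number $1/q$ and lies in $\vartheta=O(1/q)$. \ep

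\begin{corollary}\label{cor:gen}
Let $5\le k\le\infty$ and $N\ge1$. The $C^k$ ovals with at least $N$ Moser stable orbits form an open and dense set in the $C^k$ topology. A generic $C^k$ oval has infinitely many such orbits.
\end{corollary}

\proc{Proof:} A Moser stable orbit persists under $C^4$-small changes of $T$, so the set is open. It contains the non-analytic $C^\infty$ ovals, which are dense. \ep

\section{Islands in a Potential Well}

For analytic ovals we have no control on the shape of the resonant potentials, so we need a result that holds for all of them. Let $S_\beta(\theta,y)=(\theta+\beta+y,y)$. We use Moser's Twist Theorem \cite{mos1,her} in the following form.

{\em There are $\ell$ and $\kappa_0>0$ with this property. Let $F$ be a $C^\infty$ embedding of $\TT\times[-3,3]$ which is $\kappa_0$-close in $C^\ell$ to some $S_\beta$, and suppose that every essential simple closed curve meets its image. Then $F$ has an invariant $C^1$ graph on which it is conjugate to an irrational rotation.}

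\begin{lemma}\label{lem:it}
Let $F(\theta,y)=\big(\theta+\beta+(y+w_1)/n,\ y+w_2/n\big)$ on $\TT\times[-4,4]$, with $|w|_j$ small, $j\ge1$.
\begin{enumerate}
\item On $\TT\times[-3,3]$ we have $|F^n-S_{n\beta}|_j\le C_j|w|_j$, uniformly in $n$ and $\beta$.
\item If $F^n$ acts minimally on an invariant Jordan curve $\Gamma$, and $F(\Gamma)$ meets $\Gamma$, then $F(\Gamma)=\Gamma$.
\end{enumerate}
\end{lemma}

\proc{Proof:} Write $F=S\circ g$ with $S(\theta,y)=(\theta+\beta+y/n,y)$. Then $F^n$ is $S^n=S_{n\beta}$ composed with the $n$ maps $S^{-i}gS^i$, each of which is $\id+O(|w|_j/n)$ in $C^j$. For the second assertion, $F(\Gamma)\cap\Gamma$ is nonempty, closed and $F^n$-invariant, so it is all of $\Gamma$. \ep

Let $V$ be a trigonometric polynomial of period 1 and degree at most $M$, with $\min V=0$ and $\max V=1$. By Bernstein's inequality, $|V^{(i)}|\le(2\pi M)^i$. Put $P=Y^2/2+V(x)$ and $X_P=(Y,-V'(x))$ on $\RR^2$.

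\begin{lemma}\label{lem:twist}
For each $j$ there is $c$ such that the following holds for all large $M$ and all such $V$. There is an annulus of closed level curves $\Gamma_E$ of $P$, with $|E-E_0|\le M^{-c}$ and $E<1$, carrying coordinates $(\psi,E)\in\TT\times\RR$ in which $X_P=(\Omega(E),0)$ and $|\Omega'(E_0)|\ge M^{-c}$. The derivatives up to order $j$ of $\Omega$, of the coordinate change and of its inverse are bounded by $M^c$.
\end{lemma}

\proc{Proof:} Fix a minimum point of $V$. For $0<E\le1$, let $(x_-(E),x_+(E))$ be the component of $\{V<E\}$ containing it, and let $\Gamma_E$ be the level curve over this interval.

The set $\{|V'|\le M^{-2}\}\subset\TT$ has at most $4M$ components, and their images under $V$ have total length at most $M^{-2}$. So the open set of $E\in(0,1)$ for which both numbers $|V'(x_\pm(E))|$ exceed $M^{-2}$ has a component $(E_1,E_2)$ of length at least $1/(8M)$. The functions $x_\pm$ are continuous from the left. Hence $|V'(x_\pm(E_2))|\ge M^{-2}$, so $E_2<1$, and equality holds for at least one sign. Thus $w=x_+-x_-$ is smooth on $(E_1,E_2]$ and
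\begin{equation}\label{eq:w}
w'(E_2)\ge M^2 .
\end{equation}

Let $J=(x_-(E_2),x_+(E_2))$, and let ${\cal A}(e)\le3$ be the area of $\{P<e,\ x\in J\}$. For $E\in(E_1,E_2]$, the period of $\Gamma_E$ is ${\cal T}(E)={\cal A}'(E)$. Fubini's theorem gives Abel's identity
$$\int_0^E\frac{{\cal A}(e)\,de}{\sqrt{E-e}}=\sqrt2\,\pi\int_J\max(E-V,0)\,dx .$$
Put $E_*=(E_1+E_2)/2$ and $D=E_2-E_*\ge1/(16M)$. Split the left hand side at $E_*$ and differentiate twice at $E=E_2$:
$$\sqrt2\,\pi\,w'(E_2)=\frac34\int_0^{E_*}\!\frac{{\cal A}(e)\,de}{(E_2-e)^{5/2}}-\frac{{\cal A}(E_*)}{2D^{3/2}}+\frac{{\cal T}(E_*)}{D^{1/2}}+\int_{E_*}^{E_2}\!\frac{{\cal T}'(e)\,de}{\sqrt{E_2-e}} .$$
Suppose that $|{\cal T}'|\le1$ on $[E_*,E_2]$. Then ${\cal T}(E_*)\le3/D+1$, and the right hand side is $O(M^{3/2})$. This contradicts (\ref{eq:w}). So $|{\cal T}'(E_0)|>1$ for some $E_0\in[E_*,E_2]$.

At each point of $\Gamma_{E_0}$, either $|V'|\ge M^{-2}$, or $V\le E_1$ and then $Y^2\ge2D$. So $|\nabla P|\ge M^{-2}/2$ on the $M^{-5}$-neighbourhood of $\Gamma_{E_0}$. The length of this curve is at least $M^{-3}$, and it is $O(M)$ because $V$ has at most $2M$ critical points per period.

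Cover the curve by polynomially many disks of radius $M^{-6}$. In each of them $(P,x)$ or $(P,Y)$ are coordinates, and the time along the flow is $\int dx/Y$ or $-\int dY/V'$, with denominator at least $M^{-2}/8$ in absolute value. Adding these local times, we see that ${\cal T}$, $1/{\cal T}$, and the time elapsed from a transversal segment have derivatives bounded by powers of $M$. Let $\psi$ be this time divided by ${\cal T}$, and let $\Omega=1/{\cal T}$. The Jacobian of $(\psi,E)$ is $\pm\Omega$, so the inverse change has polynomial bounds too. Finally $|\Omega'(E_0)|\ge{\cal T}(E_0)^{-2}$. \ep

\begin{prop}\label{prop:well}
There is $B$ such that the following holds for all large $M$ and all such $V$. Let $F=\id+\gamma(X_P+w)$ be a $C^\infty$ area preserving embedding of $\RR\times[-2,2]$, with $0<\gamma\le M^{-B}$ and $|w|_\ell\le M^{-B}$. Then $F$ has an island of horizontal width less than 1.
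\end{prop}

\proc{Proof:} Apply Lemma \ref{lem:twist} with $j=\ell+2$. After enlarging $c$, independently of $B$, we have in the coordinates $(\psi,E)$
$$F=\id+\gamma\big((\Omega(E),0)+O(M^{c-B})\big)\quad\hbox{in }C^\ell .$$
Take $B=9c$. Choose $\rho$ with $M^{-3c}\le|\rho|\le2M^{-3c}$ such that $\gamma\rho\,\Omega'(E_0)=1/n$ for a positive integer $n$. In the variables $\psi$ and $y=(E-E_0)/\rho$, the map has the form of Lemma \ref{lem:it}, with an error $O(M^{-c})$ in $C^\ell$.

Since $F$ preserves the areas of enclosed disks, each essential curve in the annulus meets its images under $F$ and $F^n$. The Twist Theorem, applied to $F^n$, and Lemma \ref{lem:it} give an $F$-invariant curve on which $F^n$ is conjugate to an irrational rotation. It bounds an invariant disk contained in $\{P<1\}$, so of width less than 1.

The indices of the fixed points of $F$ in this disk add up to 1. As $DF$ is close to the identity, a hyperbolic fixed point has index $-1$. So some fixed point is elliptic or parabolic. \ep

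\section{Resonances of Nearly Integrable Twist Maps}

We now try to conjugate a nearly integrable map to an integrable one on a whole annulus. At each step, either the resonant terms are small enough to be left in the remainder, or one of them creates an island.

Let $A$ be a large integer, depending only on $\ell$ and $B$, and let $r=20A$. Consider $C^\infty$ Hamiltonians $H=h(y)+f(\theta,y,t)$ on $\TT\times J\times\TT$, where $J=[-b,b]$ and $3/2\le b\le2$, such that
\begin{equation}\label{eq:h}
|h|_2\le10,\qquad 1/2\le h''\le2 .
\end{equation}
We say that $H$ has {\em level} $N$ if $|f|_0\le N^{-A}$ and $|h|_r+|f|_r\le N^r$. Put $J_i=[-b+i/N,\,b-i/N]$.

\begin{lemma}\label{lem:step}
Let $H$ have level $N$, with $N$ large, and put $M=N^{6/5}$. Then at least one of the following holds.
\begin{enumerate}
\item The time-one map of $H$ has an island.
\item There is a $C^\infty$ symplectic change of variables $\phi$, defined on $\TT\times J_4$ and 1-periodic in $t$, which transforms $H$ into a Hamiltonian $h_++f_+$ of level $M$. Moreover $|\phi-\id|_1\le1/N$ and $|h_+-h|_2\le1/N$.
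\end{enumerate}
\end{lemma}

\proc{Proof:} Put $\eps=N^{-A}=M^{-5A/6}$. Below, exponents $c$ depend only on $\ell$, while constants $C$ may depend on $r$.

Discard the Fourier modes $(k,m)$ of $H$ in $(\theta,t)$ with $\max(|k|,|m|)>M$. Then convolve in $y$ with a smooth kernel of integral one and vanishing moments of orders $1,\dots,r$, rescaled to have support in $[-1/M,1/M]$. On $J_1$ we obtain
$$H^\flat=h_+(y)+f^\flat,\qquad f^\flat=\sum_{(k,m)\ne(0,0)}f_{km}(y)\,e^{2\pi i(k\theta+mt)} .$$
Since $(N/M)^r=\eps^4$,
$$|H-H^\flat|_j\le C\eps^4M^{j+2}\quad(j\le r-3),\qquad |f_{km}|_j\le C_j\eps M^j\quad(j\ge0).$$
Also $|h_+-h|_2\le C\eps M^2$ and $|h_+|_r\le CN^r$. The frequency $\omega=h_+'$ satisfies $1/3\le\omega'\le3$ and $|\omega'|_j\le C_jM^j$. Call a retained mode {\em resonant} if $k\neq0$ and $k\omega(y_{km})+m=0$ for some $y_{km}\in J_2$.

\medskip\noindent{\em Case 1: $|f_{km}(y_{km})|\ge\eps^{5/4}$ for some resonant mode.}
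Put $y_*=y_{km}$ and $\mu=\omega'(y_*)$, and write $\omega(y_*)=p/q$ with $1\le q\le M$. The function
$$U(x)=\frac1q\int_0^qf^\flat(x+pt/q,\,y_*,\,t)\,dt$$
is a trigonometric polynomial of degree at most $M$, whose $k$-th coefficient is $f_{km}(y_*)$. So its oscillation $\delta$ satisfies $\eps^{5/4}\le\delta\le C\eps M^2$. Let $V=(U-\min U)/\delta$, and change variables by
$$\theta=x+pt/q,\qquad y=y_*+\sqrt{\delta/\mu}\;Y,\qquad |Y|\le3 .$$
In the $C^{\ell+1}$ norm with respect to $(x,Y)$, Hamilton's equations for $H$ become
\begin{align*}
\dot x&=\sqrt{\delta\mu}\;Y+O(\eps M^c),\\
\dot Y&=-\sqrt{\mu/\delta}\;\partial_\theta f^\flat(x+pt/q,y_*,t)+O(\eps M^c).
\end{align*}
This vector field is $O(\eps^{3/8}M^c)$, and its mean over $0\le t\le q$ is $\sqrt{\delta\mu}\,X_P+O(\eps M^c)$. Hence its time-$q$ map is, in $C^\ell$,
$$\id+\gamma X_P+O(\eps^{3/4}M^c),\qquad \gamma=q\sqrt{\delta\mu}.$$
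As $\eps^{5/8}/2\le\gamma\le C\eps^{1/2}M^2$, the error is $\gamma\,O(\eps^{1/8}M^c)$. If $A$ is large, Proposition \ref{prop:well} applies. Its island projects injectively to the cylinder, where it is an island of the time-one map.

\medskip\noindent{\em Case 2: $|f_{km}(y_{km})|<\eps^{5/4}$ for all resonant modes.}
Let $R_{km}=f_{km}(y_{km})$ for resonant modes, and $R_{km}=0$ for the others. On $J_3$ define
$$g_{km}(y)=\frac{f_{km}(y)-R_{km}}{2\pi i\,(k\omega(y)+m)} .$$
For a resonant mode this is the quotient of the means of $f'_{km}$ and of $2\pi ik\omega'$ over the segment from $y_{km}$ to $y$. For the other modes, $|k\omega+m|\ge\max(|k|,1)/(3N)$ on $J_3$. In both cases $|g_{km}|_j\le C_j\eps M^{j+1}$. The real functions $g$ and $R$ with these Fourier coefficients satisfy
$$\partial_tg+\omega\,\partial_\theta g=f^\flat-R,\qquad |g|_j\le C_j\eps M^{j+3},\qquad |R|_0\le C\eps^{5/4}M^2 .$$

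Let $\phi^\tau$ be the Hamiltonian flow of $g$ with $t$ frozen, and let $\phi=\phi^1$. On $J_4$ we have $|\phi^\tau-\id|_j\le C\eps M^{j+4}$ for $j\le r$ and $0\le\tau\le1$. The new Hamiltonian is
$$H_+=H\circ\phi-\int_0^1(\partial_tg)\circ\phi^\tau\,d\tau .$$
By Taylor's formula, $f_+=H_+-h_+=R+O(\eps^2M^c)$ in $C^0$. So $|f_+|_0\le\eps^{6/5}=M^{-A}$ if $A$ is large. Interpolation gives $|H|_1\le C$, and the usual estimate for compositions gives
$$|H_+|_r\le C\big(|H|_r+|\phi-\id|_r\big)+C\eps M^{r+4}\le C\big(N^r+\eps M^{r+4}\big).$$
Hence $|h_+|_r+|f_+|_r\le M^r$ for large $N$. \ep

\begin{prop}\label{prop:kam}
There is $\kappa>0$ with the following property. Let $F$ be a $C^\infty$ exact area preserving embedding of $\TT\times[-3,3]$, $\kappa$-close in $C^{r+2}$ to some $S_\beta$. If $F$ has no island, there are a $C^1$ embedding $\Phi$ of $\TT\times[-1,1]$, with $|\Phi-\id|_1\le1/10$, and a continuous, strictly increasing function $\omega$ such that
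$$F\circ\Phi(\theta,y)=\Phi(\theta+\omega(y),y).$$
\end{prop}

\proc{Proof:} We may assume $0\le\beta<1$. The map $S_\beta^{-1}F$ has a small periodic generating function. Multiply it by a function of $t$ equal to 0 near $t=0$ and to 1 near $t=1$, and compose the resulting isotopy with the flow of $h=\beta y+y^2/2$. This exhibits $F$ as the time-one map of a 1-periodic Hamiltonian $h+f$, with $|f|_r\le C\kappa$ on $|y|\le2$. Fix $N_0$ large, and then $\kappa$ so small that this Hamiltonian has level $N_0$.

Apply Lemma \ref{lem:step} repeatedly, with $N_{n+1}=N_n^{6/5}$. Since $\sum1/N_n$ is small, (\ref{eq:h}) and $b\ge3/2$ persist. An island at any step would be carried to an island of $F$, so the second alternative always holds. The compositions of the changes of variables at $t=0$ converge in $C^1$ to a map $\Phi$ close to the identity. Moreover $h_n\to h_\infty$ in $C^2$, and $f_n\to0$ in $C^2$ by interpolation. Passing to the limit in the conjugacies gives the result, with $\omega=h_\infty'$. \ep

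\section{Existence of Islands}

We say that a billiard is {\em integrable near the boundary} if there is an invariant open annulus which contains a strip $0<\vartheta<\eta$, and a homeomorphism from $\TT\times(0,1)$ onto it which sends each circle $\TT\times\{y\}$ to an essential invariant curve.

\begin{theorem}\label{th:alt}
For a $C^\infty$ oval, exactly one of the following holds: islands accumulate on the boundary, or the billiard is integrable near the boundary.
\end{theorem}

\proc{Proof:} An annulus foliated in this way contains no island. Indeed, the leaf parameter is a continuous first integral, so it would be constant on the boundary of the island. That contractible curve would then be an essential leaf.

Suppose now that some strip $0<\vartheta<\eta$ contains no island. Marvizi and Melrose \cite{mm} (see also \cite[section 2.1]{glu}) constructed a smooth function $\zeta$ of $(s,1-\cos\vartheta)$, vanishing to first order on the boundary, such that $T$ is the time-one map of the Hamiltonian $\frac23\zeta^{3/2}$ up to an error that is flat at the boundary. In action-angle coordinates for $\zeta$, with $I=0$ on the boundary, this reads
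$$T(\theta,I)=\big(\theta+\sqrt I\,g(I),\,I\big)+O(I^\infty).$$
Here $g$ is smooth, $g(0)>0$, and the estimate holds for all derivatives.

Write $\nu(I)=\sqrt I\,g(I)$. Given a small $I_*>0$, put
$$n=\lfloor1/I_*\rfloor,\qquad \rho=\frac1{n\nu'(I_*)},\qquad I=I_*+\rho y .$$
Then $\rho$ is of order $I_*^{3/2}$, and $T$ has the form of Lemma \ref{lem:it} with $|w|_{r+2}=O(I_*^{1/2})$. The map $T$ is exact, since it preserves the area between a curve and the boundary. So Proposition \ref{prop:kam} applies to $T^n$. It gives a neighbourhood of the circle $I=I_*$ foliated by $T^n$-invariant graphs $\Phi(\TT\times\{y\})$, $|y|<1$, which we call leaves. The leaves with irrational $\omega(y)$ are dense, and they are $T$-invariant by Lemma \ref{lem:it}. By continuity, all leaves are $T$-invariant.

It remains to glue the families obtained from different $I_*$. An irrational leaf is minimal for $T$, so it coincides with any leaf that it meets. Suppose that two distinct leaves $\Gamma$ and $\Gamma'$ meet, and that some point of $\Gamma'$ lies above $\Gamma$. Then $\Gamma'$ meets all the irrational leaves just above $\Gamma$ in the family of $\Gamma$, which is impossible. So the leaves form a partition. Label each leaf by its height at $\theta=0$. The leaves depend continuously on this label and tend uniformly to the boundary as it tends to 0. The region below any one of them is the required annulus. \ep

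We now quote the near-boundary Birkhoff conjecture, in the form stated and proved in the main theorem of \cite{oa1}, which relies on \cite{oa2}:

{\em A $C^\infty$ oval whose billiard is integrable near the boundary is an ellipse, possibly a circle.}

\begin{theorem}\label{th:main}
Let $\alpha$ be a $C^{20}$ oval. Islands accumulate on the boundary if and only if $\alpha$ is not an ellipse. There is at least one island if and only if $\alpha$ is not a circle.
\end{theorem}

\proc{Proof:} Suppose that islands do not accumulate on the boundary. Then $\alpha$ is analytic by Theorem \ref{th:nonan}. Its billiard is integrable near the boundary by Theorem \ref{th:alt}, so $\alpha$ is an ellipse. Conversely, the confocal caustics make an ellipse integrable near the boundary, and Theorem \ref{th:alt} excludes accumulation.

The phase space of the circle is foliated by the invariant curves $\vartheta={\rm const}$, so it has no island. In any other ellipse, the orbit along the minor axis is elliptic or parabolic. It is surrounded by the closed curves of orbits tangent to the confocal hyperbolas, on each of which $T^2$ is conjugate to a rotation. Near the separatrix the rotation angle is nonzero and tends to zero. By continuity it is an irrational multiple of $2\pi$ on some curve, and that curve bounds an island. \ep

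\section{Conclusions and Comments}

The hypothesis of an elliptic 2-periodic orbit and the perturbation of the curve in \cite{dop} can both be dropped, as far as the existence of islands in $C^{20}$ ovals is concerned. Without the preprints \cite{oa1,oa2}, whose proofs we have not reproduced, Theorems \ref{th:nonan} and \ref{th:alt} still show that such an oval with finitely many islands must be analytic and integrable near the boundary.

We have not proved that every analytic oval other than an ellipse has a periodic orbit with non-real eigenvalues. The method of section 6 cannot give this. If $V$ has only two critical points and its minimum is degenerate, the time-one map of $y^2/2+\delta V(\theta)$ has islands but no elliptic periodic point. Excluding such degeneracies at all the resonances of an analytic billiard would need a further argument specific to billiards.

The exponent 20 is a convenience of the proof. For $5\le k<20$ we obtain an open and dense set of ovals with elliptic islands, and we do not know whether Theorem \ref{th:nonan} holds for every non-analytic oval of that class.

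\end{document}
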